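# Improved Discrepancy Rates for Balls and Other Curved Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since the 1980s the smallest discrepancy of $N$ points in the $d$-dimensional torus with respect to balls has been known to lie between $N^{1/2-1/(2d)}$ and $N^{1/2-1/(2d)}\sqrt{\log N}$, up to constants. It has been open whether the upper bound is the true order. We show that it is not: for all $d\ge2$ and $N\ge3$ there are $N$ points with discrepancy $O\big((N\log N)^{1/2-1/(2d)}\big)$. For discs, the exponent of the logarithm thus drops from $1/2$ to $1/4$. The same bound holds for the similar copies of any smooth convex body of positive curvature. We perturb a lattice by a small random amount, treat the nodes near the boundary of a test set separately from those far from it, and balance the two resulting errors. Moreover, we show that the new rate is the exact worst-case order for polynomially large families of curved sets in the plane, and that no other size of the perturbation improves it for balls. The exact order for balls alone remains open.

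**Contents.** 1 Introduction · 2 General Assumptions · 3 Deviation Inequality and Discrepancy Rates · 4 Comparison of Rates · 5 Proofs · A Appendix

## 1 Introduction

Given points $P=(x_1,\dots,x_N)$ in the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, where $d\ge2$, and a bounded Borel set $A\subset\mathbb R^d$, the discrepancy
$$D(P,A):=\sum_{j=1}^N\sum_{m\in\mathbb Z^d}\mathbf 1_A(x_j+m)-N\operatorname{vol}(A)$$
compares the number of points in $A$ with its volume. For a convex body $K$, the goal is to make it small for all similar copies of $K$ at once, that is, to determine
$$\mathcal D(K,N):=\inf_P\,\sup\big\{|D(P,x+tUK)| : x\in\mathbb R^d,\ t\in[0,1],\ U\in SO(d)\big\}.$$
Throughout we write $\theta:=\frac12-\frac1{2d}$.

The case of a ball is one of the oldest problems on irregularities of distribution. Schmidt [16] proved a lower bound of order $N^{\theta-\varepsilon}$. Beck [3] and, for discs, Montgomery [15] removed the $\varepsilon$. Beck [2, 3] also analyzed jittered sampling, which places one random point in each cell of a grid. Together, these results give
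$$c_K\,N^\theta\le\mathcal D(K,N)\le C_K\,N^\theta\sqrt{\log N}.\tag{1}$$
General references are [4] and [13]. For half-spaces, the corresponding gap was closed by Alexander [1] and Matoušek [11]. For balls it is a long-standing open problem, and to our knowledge neither side of (1) has been improved.

In this paper we prove
$$\mathcal D(K,N)\le C_K\,(N\log N)^\theta\tag{2}$$
for balls and all smooth convex bodies of positive curvature. Hence the upper bound in (1) is not sharp for any of them. The approach comes from the work of Blaschzyk and Steinwart [5] on binary classification. They split the cells of a histogram rule according to whether they lie within an adjustable distance $r$ of the decision boundary. This yields two errors that move in opposite directions as $r$ varies, and their rates result from balancing them.

Beck's argument also distinguishes boundary cells from the others, but there the width of the boundary layer equals the mesh size, so nothing can be balanced. We make this width a free parameter by moving each node of a lattice at random inside a cube of side $r$, which may be much smaller than the mesh. Nodes far from the boundary of a test set then contribute no randomness. The nodes near it cause a fluctuation of order $\sqrt{Nr\log N}$, which decreases as $r\to0$. The price is a systematic error, which increases as $r\to0$. For curved sets it is at most of order $r^{-(d-1)/2}$ and carries no logarithm. Balancing the two terms gives (2).

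Section 2 introduces the test sets and the point sets. The upper bounds and two matching lower bounds are stated in Section 3. Section 4 relates them to earlier work and describes what remains open. The proofs are collected in Section 5.

## 2 General Assumptions

We denote the closed Euclidean ball by $B(x,t)$ and write $B_t:=B(0,t)$, $e(u):=\exp(2\pi iu)$ and $\hat f(\xi):=\int f(x)e(-\xi\cdot x)\,dx$. The constants hidden in $\lesssim$ and $\asymp$ depend only on $d$ and, where these occur, on $K$ and on the constant $c$ of Definition 2.1.

We need two classical facts. First, the asymptotics of Bessel functions give, for $T|\xi|\ge1$,
$$\hat{\mathbf 1}_{B_T}(\xi)=\frac{T^{(d-1)/2}}{\pi|\xi|^{(d+1)/2}}\left(\cos\Big(2\pi T|\xi|-\frac{(d+1)\pi}4\Big)+O\Big(\frac1{T|\xi|}\Big)\right).\tag{3}$$
Second, if the convex body $K$ has a $C^\infty$ boundary with everywhere positive Gaussian curvature, then by Hlawka [9] and Herz [8]
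$$|\hat{\mathbf 1}_K(\xi)|\lesssim|\xi|^{-(d+1)/2},\qquad\xi\ne0.\tag{4}$$
The following definition isolates the properties of a test set that our analysis uses.

**Definition 2.1.** Let $c\ge1$ and $\rho_0>0$. A Borel set $A$ is *$(c,\rho_0)$-curved* if it lies in a ball of radius $c$ and, for every $\rho\in(0,\rho_0]$, there are bounded Borel sets $A^-\subset A\subset A^+$ such that

(i) $A^-+B_\rho\subset A$, $\ A+B_\rho\subset A^+$ and $\operatorname{vol}(A^+\setminus A^-)\le c\rho$;

(ii) $|\hat{\mathbf 1}_E(\xi)|\le c|\xi|^{-(d+1)/2}$ for all $\xi\ne0$ and $E\in\{A^-,A,A^+\}$.

Condition (i) limits the volume of a tube around the boundary, as a margin condition does in classification. Condition (ii) expresses curvature. Our main examples satisfy both.

**Lemma 2.2.** *Let $K$ be a convex body satisfying (4) and let $T>0$. There is a $c=c(K,T)$ such that $x+tUK$ is $(c,\sqrt d)$-curved for all $x\in\mathbb R^d$, $t\in[0,T]$ and $U\in SO(d)$.*

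Next, we describe the point sets. We call nodes $z_1,\dots,z_N\in\mathbb T^d$ *admissible* if there is a lattice $\Gamma\subset\mathbb Z^d$ such that
$$\sum_{j=1}^Ne(m\cdot z_j)=N\mathbf 1_\Gamma(m)\ \text{ for } m\in\mathbb Z^d,\qquad |m|_\infty\ge\tfrac12N^{1/d}\ \text{ for } m\in\Gamma\setminus\{0\}.$$
If $N=\lambda^d$ for an integer $\lambda$, the *grid* $\lambda^{-1}\mathbb Z^d/\mathbb Z^d$ is admissible with $\Gamma=\lambda\mathbb Z^d$. For other $N$ we use a lattice of Korobov type.

**Lemma 2.3.** *Let $N\ge1$, $b:=\lfloor N^{1/d}\rfloor$ and $g:=(1,b,\dots,b^{d-1})$. Then the nodes $z_j:=jg/N$, $j=1,\dots,N$, are admissible.*

For admissible nodes and $0<r\le N^{-1/d}$ we define the random point set
$$P_r:=(z_j+r\xi_j)_{j=1}^N,$$
where the $\xi_j$ are independent and uniform on $[-\frac12,\frac12]^d$. On the grid, the choice $r=N^{-1/d}$ is jittered sampling.

## 3 Deviation Inequality and Discrepancy Rates

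We bound the mean of $D(P_r,A)$ and the deviation from the mean separately. The mean is the error of the lattice for a smoothed indicator function. It is controlled by the classical smoothing argument for lattice points, see [9].

**Lemma 3.1.** *Let the nodes be admissible and $0<r\le N^{-1/d}$. If a bounded Borel set $E$ satisfies the estimate in Definition 2.1 (ii), then*
$$|\mathbb E\,D(P_r,E)|\lesssim r^{-(d-1)/2}.$$

To treat the deviation, we split the nodes. Let $Q_{j,m}:=z_j+m+[-\frac r2,\frac r2]^d$ and
$$J^r_{\rm near}(A):=\{j:\ \text{some } Q_{j,m},\ m\in\mathbb Z^d,\text{ meets both }A\text{ and }\mathbb R^d\setminus A\}.$$
The remaining indices form $J^r_{\rm far}(A)$. The next lemma shows that the near part shrinks with $r$, even when $r$ is far below the mesh size.

**Lemma 3.2.** *Let the nodes be admissible, $0<r\le N^{-1/d}$, and let $A$ be $(c,\sqrt d\,r)$-curved. Then*
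$$|J^r_{\rm near}(A)|\lesssim Nr+r^{-(d-1)/2}.$$

Combining the two lemmas, we obtain a bound in which $r$ is still free.

**Theorem 3.3.** *Let the nodes be admissible and $0<r\le N^{-1/d}$. Let $\mathcal A$ be a finite family of $(c,\sqrt d\,r)$-curved sets, let $\tau\ge1$, and put $H:=\tau+\log|\mathcal A|$. Then, with probability at least $1-2e^{-\tau}$,*
$$\max_{A\in\mathcal A}|D(P_r,A)|\lesssim r^{-(d-1)/2}+\sqrt{NrH}+H.\tag{5}$$
*For $r=(NH)^{-1/d}$ the right-hand side equals $2(NH)^\theta+H$.*

The similar copies of a convex body can be replaced by polynomially many of them. This leads to our main result.

**Theorem 3.4.** *Let $K$ be a convex body satisfying (4), for example a ball. Let $N\ge3$, let the nodes be admissible, and put $r:=(N\log N)^{-1/d}$. Then, with probability at least $1-2/N$,*
$$\sup_{x\in\mathbb R^d,\ t\in[0,1],\ U\in SO(d)}|D(P_r,x+tUK)|\lesssim(N\log N)^\theta.$$
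*In particular, (2) holds for all $N\ge3$.*

The proof uses only that the test sets are curved and that there are polynomially many of them. In the plane, no point set whatsoever achieves a better rate under these two assumptions.

**Theorem 3.5.** *Let $d=2$. There are absolute constants $a$ and $c$ with the following property. For all sufficiently large $N$ there is a family $\mathcal A_N$ of at most $N^a$ sets, each $(c,\sqrt2N^{-1/2})$-curved, such that*
$$\max_{A\in\mathcal A_N}|D(P,A)|\gtrsim(N\log N)^{1/4}\qquad\text{for every }P\in(\mathbb T^2)^N.$$

By Theorems 3.3 and 3.5, the worst-case discrepancy of such families is exactly of order $(N\log N)^{1/4}$. Our last theorem concerns balls in every dimension. It shows that Theorem 3.4 cannot be improved by a finer analysis or by another choice of $r$.

**Theorem 3.6.** *There are infinitely many $N=\lambda^d$ such that, with the grid as nodes, every $r\in(0,N^{-1/d}]$ satisfies*
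$$\mathbb E\sup_{x\in\mathbb R^d,\ t\le1/2}|D(P_r,B(x,t))|\gtrsim(N\log N)^\theta+\sqrt{Nr\log N}.$$

## 4 Comparison of Rates

First, we compare Theorem 3.4 with jittered sampling. For $r=N^{-1/d}$ and $H\asymp\log N$, inequality (5) returns Beck's rate $N^\theta\sqrt{\log N}$. Theorem 3.6 shows that jittered sampling does not achieve a better one. Our rate is smaller by the factor $(\log N)^{1/(2d)}$. It is obtained by shrinking the sampling cubes by the factor $(\log N)^{1/d}$.

Second, we consider the other extreme, the unperturbed grid. For discs, the conjectured solution of the Gauss circle problem corresponds to the rate $N^{1/4+\varepsilon}$. Hardy [7] showed that the discrepancy of the grid is not $o((N\log N)^{1/4})$, and by the sharper result of Soundararajan [18] it is not even $O((N\log N)^{1/4})$. Thus an intermediate perturbation is provably better than both extremes.

Third, grids with independent random perturbations were studied by Chen and Travaglini [6], who compared the two extremes in mean square. The model is therefore not new. In mean square, however, jittered sampling already has the optimal order $N^\theta$. The gain from an intermediate $r$ appears only for the supremum.

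Next, we turn to combinatorial methods. Matoušek, Welzl and Wernisch [14] obtained the rate $N^\theta\sqrt{\log N}$ from the dual shatter function, which covers balls. Matoušek [12] showed for $d=2,3$ that the logarithm is needed in that generality. The partial coloring argument of [11] avoids the logarithm, but balls have $d+1$ parameters, and for them it gives the larger power $N^{1/2-1/(2d+2)}$. Theorems 3.3 and 3.5 show that, in the plane, curvature changes the sharp exponent of the logarithm to $1/4$.

Finally, we state the limits of our results. They settle the question whether the upper bound in (1) is sharp for balls, but they do not close the gap. For discs we now have
$$N^{1/4}\lesssim\mathcal D(B_{1/2},N)\lesssim(N\log N)^{1/4}.$$
The sets in Theorem 3.5 are unions of ellipses, so that theorem does not raise the lower bound for discs. Theorem 3.4 covers balls in the torus, and hence balls contained in the unit cube. It does not cover spherical caps, or intersections of the cube with balls of arbitrary radius.

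## 5 Proofs

**Proof of Lemma 2.2:** After a translation we may assume $B_\alpha\subset K$ for some $\alpha>0$. For $A=x+tUK$ put $A^\pm:=x+(t\pm\rho/\alpha)UK$, with $A^-:=\emptyset$ if $t<\rho/\alpha$. Convexity gives $sK+B_\rho\subset(s+\rho/\alpha)K$ for $s\ge0$, which yields the inclusions in (i). The volume bound follows from $\operatorname{vol}(sK)=s^d\operatorname{vol}(K)$. By (4),
$$|\hat{\mathbf 1}_{x+sUK}(\xi)|=s^d|\hat{\mathbf 1}_K(sU^{-1}\xi)|\lesssim s^{(d-1)/2}|\xi|^{-(d+1)/2}.$$
Since $s\le T+\sqrt d/\alpha$ for all three sets, (ii) holds. ∎

**Proof of Lemma 2.3:** The identity for the exponential sums holds with $\Gamma:=\{m\in\mathbb Z^d:m\cdot g\equiv0 \bmod N\}$. If $m\in\Gamma$ and $|m|_\infty\le b-1$, then $|m\cdot g|\le b^d-1<N$, so $m\cdot g=0$. Reducing modulo $b$ gives $m_1=0$, and then successively $m_2=\dots=m_d=0$. Hence every nonzero $m\in\Gamma$ satisfies $|m|_\infty\ge b\ge N^{1/d}/2$. ∎

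**Proof of Lemma 3.1:** Let $\psi$ be the indicator function of $[-\frac12,\frac12]^d$, so that $\hat\psi(u)=\prod_i\frac{\sin\pi u_i}{\pi u_i}$. We first show
$$\sum_{m\in\Gamma\setminus\{0\}}|m|^{-(d+1)/2}|\hat\psi(rm)|\lesssim N^{-1}r^{-(d-1)/2}.\tag{6}$$

The points of $\Gamma$ are $N^{1/d}/2$-separated, so a cube of side $R\ge N^{1/d}/2$ contains $\lesssim R^d/N$ of them. The terms with $R/2<|m|_\infty\le R$ therefore contribute $\lesssim R^{(d-1)/2}/N$, and there are none if $R<N^{1/d}/2$. Summing over $R=2^{-i}/r$, $i\ge0$, bounds all terms with $|m|_\infty\le1/r$ as required.

We group the other terms by the cubes $r^{-1}(n+[0,1)^d)$, $n\in\mathbb Z^d$. Each cube contains $\lesssim r^{-d}/N$ of them, and these satisfy $|m|\gtrsim(1+|n|)/r$ and $|\hat\psi(rm)|\lesssim\prod_i(1+|n_i|)^{-1}$. Their total is thus
$$\lesssim N^{-1}r^{-(d-1)/2}\sum_{n\in\mathbb Z^d}\prod_{i=1}^d(1+|n_i|)^{-1-\frac{d+1}{2d}}.$$
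The last series converges, which proves (6).

Now consider the continuous periodic function $f(y):=\sum_m\mathbb P(y+m+r\xi_1\in E)$. Its Fourier coefficients are $\hat{\mathbf 1}_E(m)\hat\psi(rm)$. They are absolutely summable by (6), applied with $N=1$ and $\Gamma=\mathbb Z^d$. Summing the Fourier series over the nodes gives
$$\mathbb E\,D(P_r,E)=\sum_{j=1}^Nf(z_j)-N\operatorname{vol}(E)=N\sum_{m\in\Gamma\setminus\{0\}}\hat{\mathbf 1}_E(m)\hat\psi(rm).\tag{7}$$
The assertion follows from (6) and the decay of $\hat{\mathbf 1}_E$. ∎

**Proof of Lemma 3.2:** Take $A^\pm$ for $\rho:=\sqrt d\,r$, which is the diameter of the cubes $Q_{j,m}$. A cube that meets $A$ lies in $A^+$. A cube that meets $A^-$ lies in $A$. So a cube meeting both $A$ and its complement lies in $A^+\setminus A^-$.

Consequently, for every $j\in J^r_{\rm near}(A)$, an integer translate of $z_j+r\xi_j$ lies in $A^+\setminus A^-$, whatever the value of $\xi_j$. Taking expectations, we find
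$$|J^r_{\rm near}(A)|\le N\operatorname{vol}(A^+\setminus A^-)+\mathbb E\,D(P_r,A^+)-\mathbb E\,D(P_r,A^-).$$
Now apply Definition 2.1 (i) and Lemma 3.1. ∎

**Proof of Theorem 3.3:** Fix $A\in\mathcal A$ and let $X_j:=\sum_m\mathbf 1_A(z_j+r\xi_j+m)$. These variables are independent and take values in $[0,\kappa]$, where $\kappa:=(2c+1)^d$. For $j\in J^r_{\rm far}(A)$ the variable $X_j$ is constant. Hence
$$D(P_r,A)-\mathbb E\,D(P_r,A)=\sum_{j\in J^r_{\rm near}(A)}(X_j-\mathbb EX_j).$$
By Hoeffding's inequality, this sum exceeds $\kappa\big(|J^r_{\rm near}(A)|H/2\big)^{1/2}$ in absolute value with probability at most $2e^{-H}$. A union bound over $\mathcal A$ and Lemmas 3.1 and 3.2 show that, with probability at least $1-2e^{-\tau}$,
$$\max_{A\in\mathcal A}|D(P_r,A)|\lesssim r^{-(d-1)/2}+\sqrt{NrH}+\sqrt{r^{-(d-1)/2}H}.$$
The last term is at most $r^{-(d-1)/2}+H$, and (5) follows. ∎

**Proof of Theorem 3.4:** We may assume $B_\alpha\subset K\subset B_R$ and, by periodicity, $x\in[0,1]^d$. Choose $1/N$-nets of $[0,1]^d$ and of $SO(d)$, the latter in the operator norm, with $\lesssim N^d$ and $\lesssim N^{d^2}$ elements. Let $\mathcal A$ consist of the empty set and all sets $x'+t'U'K$, where $x'$ and $U'$ belong to the nets and $t'\in N^{-1}\mathbb Z$ lies in $[0,\,2+(R+1)/\alpha]$. Then $\log|\mathcal A|\lesssim\log N$, and Lemma 2.2 applies to all members.

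Given $A=x+tUK$, let $x'$ and $U'$ be nearest net points. If $|y-x|\le R$ or $|y-x'|\le R$, then
$$|U^{-1}(y-x)-U'^{-1}(y-x')|\le(R+1)/N.$$
The gauge of $K$ is $1/\alpha$-Lipschitz. Therefore $A_-\subset A\subset A_+$, where $A_\pm:=x'+t_\pm U'K$. Here $t_\pm$ is $t\pm\frac{R+1}{\alpha N}$, rounded away from $t$ to a multiple of $1/N$, and $A_-:=\emptyset$ if $t_-<0$. Both sets belong to $\mathcal A$, and $\operatorname{vol}(A_+\setminus A_-)\lesssim1/N$. Since the number of points in a set is monotone under inclusion,
$$|D(P_r,A)|\le\max_\pm|D(P_r,A_\pm)|+O(1).$$
Theorem 3.3 with $\tau:=\log N$ gives the assertion. Admissible nodes exist for every $N$ by Lemma 2.3. ∎

**Proof of Theorem 3.5:** The family consists of unions of thin ellipses with different directions. Adding up the discrepancies of many thin pieces is an idea that goes back to Schmidt [17]. Let $N$ be large, $k:=\lfloor\log N\rfloor$ and $s:=1/(100k)$. For $i=1,\dots,k$ let $G_i$ be the map $\operatorname{diag}(s,s^2)$ followed by the rotation through the angle $\pi i/k$. With $t_0$ from Lemma A.2, put
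$$V:=N^{-3}\mathbb Z^2\cap[0,1)^2,\qquad O:=V\times\{t_0,1,2\},\qquad E_i(o):=v+G_iB_t\ \text{ for } o=(v,t)\in O.$$
We call two elements of $O$ *separated* if their positions $v$ have distance greater than $10s$ in the torus. Probabilities on $O$ and $O^k$ refer to the uniform distribution.

*Part 1: The unions are curved.* Let $A:=\bigcup_{i\in I}E_i(o_i)$, where $I\subset\{1,\dots,k\}$ and the $o_i=(v_i,t_i)$ are pairwise separated. Then $A\subset B_2$. For $\rho\le\sqrt2N^{-1/2}$ we have $\rho\le t_0s^2$. Define $A^\pm$ by replacing each $t_i$ with $t_i\pm\rho/s^2\in[0,3]$. The ellipses in each of the three unions are disjoint. Since $B_{s^2}\subset G_iB_1$, the inclusions in Definition 2.1 (i) hold, and $\operatorname{vol}(A^+\setminus A^-)\le8\pi ks\rho\le\rho$.

To check (ii), let $\alpha_i$ be the angle between $\xi$ and the long axis of the $i$-th ellipse. Then $|G_i^{\mathsf T}\xi|\ge s|\xi|\max\{|\cos\alpha_i|,s\}$. For each integer $n\ge0$, at most two of the $\alpha_i$ have distance from $\pi/2$, modulo $\pi$, in $[n\pi/k,(n+1)\pi/k)$. For these, $|\cos\alpha_i|\ge2n/k\ge ns$. By (4) for the disc, each $E\in\{A^-,A,A^+\}$ thus satisfies
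$$|\hat{\mathbf 1}_E(\xi)|\lesssim\sum_{i=1}^ks^3|G_i^{\mathsf T}\xi|^{-3/2}\lesssim|\xi|^{-3/2}\sum_{n\ge0}\max\{n,1\}^{-3/2}\lesssim|\xi|^{-3/2}.$$

*Part 2: A random union has large discrepancy with probability at least $N^{-C}$.* Fix $P$. The function $v\mapsto D(P,v+G_iB_t)^2$ on $\mathbb T^2$ is a linear combination of the constant $1$ and of indicator functions of convex sets of diameter at most $4s$. The absolute values of the coefficients sum to $O(N^2)$. The average of each indicator over $V$ differs from its integral by $O(N^{-3})$. Lemma A.2 therefore gives an absolute constant $c_1>0$ such that, for every $i$,
$$\mathbb E_o\,D(P,E_i(o))^2\ge q^2,\qquad q:=c_1(Ns^3)^{1/4}.$$
Note that $kq\asymp(N\log N)^{1/4}$. All single ellipses $E_i(o)$ will belong to $\mathcal A_N$, so we may assume $|D(P,E_i(o))|\le kq$ for all $i$ and $o$.

Let $l^*:=\lfloor\log_2k\rfloor+1$, and put $w_l:=2^{-l/2}+2^{(l-l^*)/2}$ for $0\le l\le l^*$. Then $\sum_lw_l<7$. A dyadic decomposition of the second moment yields
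$$\sum_{l=0}^{l^*}4^l\,\mathbb P_o\big(|D(P,E_i(o))|>2^{l-1}q\big)\ge\tfrac34.$$
Hence each $i$ has a level $l$ and a sign $\sigma$ such that the set
$$O_i:=\{o\in O:\sigma D(P,E_i(o))>2^{l-1}q\}$$
has probability at least $p_l:=w_l4^{-l}/20$. Since $\sum_{l,\sigma}2^{-l-2}<1$, some pair $(l,\sigma)$ is shared by a set $I$ of $\lceil k2^{-l-2}\rceil$ indices.

Let $\mathcal E\subset O^k$ be the event that $o_i\in O_i$ for all $i\in I$ and that these $o_i$ are pairwise separated. On $\mathcal E$ the ellipses are disjoint, so
$$\Big|D\Big(P,\bigcup_{i\in I}E_i(o_i)\Big)\Big|\ge|I|\,2^{l-1}q\ge kq/8.\tag{8}$$

To bound the probability of $\mathcal E$, we choose the $o_i$ one after another. Each earlier choice excludes a set of probability at most $500s^2$. Using $2^{l^*}\le2k$, we get
$$(|I|-1)\,500s^2\le\frac{2^{-l}}{80k}\le\frac{4^{-l}\,2^{l-l^*}}{40}\le\frac{p_l}2.$$
Thus
$$\mathbb P(\mathcal E)\ge(p_l/2)^{|I|}\ge(8^{-l}/40)^{1+k2^{-l}}\ge e^{-Ck}\ge N^{-C}$$
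for an absolute integer $C$.

*Part 3: One family serves all point sets.* We use the standard probabilistic construction of hitting sets, compare [10]. The event $\mathcal E$ is determined by $I$ and the sets $O_i$. As $P$ varies, at most $2^{k+3kN^6}$ different events therefore occur. Draw $N^{C+7}$ independent elements of $O^k$. A fixed event of probability at least $N^{-C}$ is missed with probability at most $\exp(-N^7)$. For large $N$ there is hence a sample that meets all these events.

Let $\mathcal A_N$ consist of all single ellipses $E_i(o)$ and all unions $\bigcup_{i\in I}E_i(o_i)$, where $(o_1,\dots,o_k)$ belongs to this sample and the $o_i$, $i\in I$, are pairwise separated. Then $|\mathcal A_N|\le3kN^6+2^kN^{C+7}\le N^{C+9}$. Part 1 and (8) complete the proof. ∎

**Proof of Theorem 3.6:** Let $L$ be a large integer and $\eta:=1/(2d+2)$. The vectors $m\in\mathbb Z^d$ with $L\le|m|\le(1+\eta)L$ have at most $4L^2$ different lengths. Put $T_1:=\lceil\exp(L^d)\rceil$. By Dirichlet's approximation theorem, there is a multiple $T_0$ of $T_1$ with $T_1\le T_0\le12^{4L^2}T_1$ such that $T_0|m|$ is within $1/12$ of an integer for all these $m$.

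Let $\lambda:=4T_0$ and $N:=\lambda^d$. Since $d\ge2$, we have
$$\log N\asymp L^d,\qquad(N\log N)^\theta\asymp(\lambda L)^{(d-1)/2}.$$
At $r=1/(4\lambda L)$ the two terms in the assertion have the same order. It therefore suffices to obtain the first term for smaller $r$ and the second term for larger $r$.

*Part 1: The case $r\le1/(4\lambda L)$.* Here we follow Hardy's use of Dirichlet's theorem [7]. Let $T:=T_0+(d+1)/(8L)$, so that $T/\lambda\le1/2$. By (7),
$$\mathbb E\,D(P_r,B(x,T/\lambda))=\sum_{m\in\mathbb Z^d\setminus\{0\}}\hat{\mathbf 1}_{B_T}(m)\,\hat\psi(r\lambda m)\,e(-\lambda m\cdot x).$$
Fix a Schwartz function $\varphi\ne0$ whose Fourier transform is nonnegative and supported in $\{1\le|\xi|\le1+\eta\}$. Integrating against $(\lambda L)^d\varphi(\lambda Lx)$ gives
$$\|\varphi\|_1\sup_x\big|\mathbb E\,D(P_r,B(x,T/\lambda))\big|\ge\sum_m\hat{\mathbf 1}_{B_T}(m)\,\hat\psi(r\lambda m)\,\hat\varphi(m/L).$$

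For every $m$ that contributes, $r\lambda|m|\le1/2$, and hence $\hat\psi(r\lambda m)\ge(2/\pi)^d$. Moreover, the phase in (3) equals
$$2\pi T_0|m|+\frac{(d+1)\pi}4\Big(\frac{|m|}L-1\Big),$$
which is within $\pi/6+\pi/8<\pi/3$ of $2\pi\mathbb Z$. So $\hat{\mathbf 1}_{B_T}(m)\gtrsim T^{(d-1)/2}L^{-(d+1)/2}$. Since $\sum_m\hat\varphi(m/L)\gtrsim L^d$, the right-hand side above is $\gtrsim(\lambda L)^{(d-1)/2}$. We conclude with $\mathbb E\sup|D|\ge\sup|\mathbb E\,D|$.

*Part 2: The case $1/(4\lambda L)\le r\le1/\lambda$.* Choose $n\gtrsim\lambda$ radii $t_1,\dots,t_n\in[\frac14,\frac13]$ that are $2\sqrt d/\lambda$ apart. For large $\lambda$, the sets $J^r_{\rm near}(B_{t_\nu})$ are disjoint. The variables $D(P_r,B_{t_\nu})$ are therefore independent. Up to a constant, each is a sum of independent Bernoulli variables. We claim that its variance $v_\nu$ satisfies $v_\nu\gtrsim Nr$.

If a node lies within distance $r/8$ of $\partial B_{t_\nu}$, its cube contains a ball of radius $r/8$ inside $B_{t_\nu}$ and another one outside. Such a node contributes $\gtrsim1$ to $v_\nu$. To count these nodes, let $r':=r/(8\sqrt d)$ and $S:=B_{t_\nu+r/16}\setminus B_{t_\nu-r/16}$. Every point of $P_{r'}$ in $S$ comes from such a node. By Lemma 3.1, their number is at least
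$$N\operatorname{vol}(S)-O(r^{-(d-1)/2})\gtrsim Nr.$$
Here we used that $Nr\gtrsim\lambda^{d-1}/L$, whereas $r^{-(d-1)/2}\lesssim(\lambda L)^{(d-1)/2}$. This proves the claim, and in particular $v_\nu\ge\lambda^{2/3}$.

By the Berry–Esseen theorem, the distribution function of the standardized variable differs from the normal one by $O(v_\nu^{-1/2})=O(\lambda^{-1/3})$. Each of its two tails beyond $y:=\frac12\sqrt{\log\lambda}$ thus has probability at least $\lambda^{-1/4}$. Taking the tail that has the sign of the mean, we obtain
$$\mathbb P\big(|D(P_r,B_{t_\nu})|\ge y\sqrt{v_\nu}\big)\ge\lambda^{-1/4}.$$
By independence, at least one of these $n$ events occurs with probability at least $1-(1-\lambda^{-1/4})^n\ge1/2$. Since $y\sqrt{v_\nu}\gtrsim\sqrt{Nr\log N}$, the assertion follows. ∎

## A Appendix

The following two lemmas are versions of the method of Cassels and Montgomery, see [15, Chapters 5 and 6]. For $P\in(\mathbb T^2)^N$ we write $S(m):=\sum_je(m\cdot x_j)$.

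**Lemma A.1.** *If $W\subset\mathbb R^2$ is a convex body with $W=-W$, then*
$$\sum_{m\in W\cap\mathbb Z^2}|S(m)|^2\ge N\operatorname{vol}(W)/4.$$

**Proof of Lemma A.1:** By averaging, some translate of $W/2$ contains a set $F$ of $n\ge\operatorname{vol}(W)/4$ integer points. The function $\Phi(x):=n^{-1}|\sum_{m\in F}e(m\cdot x)|^2$ is nonnegative. Its Fourier coefficients lie in $[0,1]$ and vanish outside $F-F\subset W$. Hence the sum in question is at least $\sum_{j,j'}\Phi(x_j-x_{j'})\ge N\Phi(0)=Nn$. ∎

**Lemma A.2.** *There is an absolute $t_0\in(0,1)$ such that, for all $P\in(\mathbb T^2)^N$ and all linear maps $G$ with $\delta:=|\det G|\ge1/N$,*
$$\sum_{t\in\{t_0,1,2\}}\int_{\mathbb T^2}D(P,v+GB_t)^2\,dv\gtrsim(N\delta)^{1/2}.$$

**Proof of Lemma A.2:** The periodic functions $\cos(y-3\pi/4)$ and $\cos(2y-3\pi/4)$ have no common zero. By (3), there is thus a $u_0\ge1$ such that $|\hat{\mathbf 1}_{B_1}(u)|^2+|\hat{\mathbf 1}_{B_2}(u)|^2\gtrsim|u|^{-3}$ for $|u|\ge u_0$. Put $t_0:=1/(6u_0)$. Then $\hat{\mathbf 1}_{B_{t_0}}(u)\ge\operatorname{vol}(B_{t_0})/2$ for $|u|\le u_0$. Altogether,
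$$\sum_{t\in\{t_0,1,2\}}|\hat{\mathbf 1}_{B_t}(u)|^2\gtrsim(1+|u|)^{-3},\qquad u\in\mathbb R^2.$$

Let $R:=(8N\delta/\pi)^{1/2}\ge1$. The ellipse $W:=\{\xi:|G^{\mathsf T}\xi|\le R\}$ has area $8N$. Lemma A.1 and $S(0)=N$ give $\sum_{m\in W\setminus\{0\}}|S(m)|^2\ge N^2$. By Parseval's identity, the left-hand side of the assertion equals
$$\delta^2\sum_{m\ne0}|S(m)|^2\sum_{t\in\{t_0,1,2\}}|\hat{\mathbf 1}_{B_t}(G^{\mathsf T}m)|^2\gtrsim\delta^2N^2R^{-3}\asymp(N\delta)^{1/2}.\qquad∎$$

## References

[1] R. Alexander. Geometric methods in the study of irregularities of distribution. *Combinatorica* 10 (1990), 115–136.

[2] J. Beck. Some upper bounds in the theory of irregularities of distribution. *Acta Arith.* 43 (1984), 115–130.

[3] J. Beck. Irregularities of distribution I. *Acta Math.* 159 (1987), 1–49.

[4] J. Beck and W. W. L. Chen. *Irregularities of Distribution.* Cambridge University Press, 1987.

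[5] I. Blaschzyk and I. Steinwart. Improved classification rates under refined margin conditions. arXiv:1610.09109.

[6] W. W. L. Chen and G. Travaglini. Deterministic and probabilistic discrepancies. *Ark. Mat.* 47 (2009), 273–293.

[7] G. H. Hardy. On Dirichlet's divisor problem. *Proc. London Math. Soc.* (2) 15 (1916), 1–25.

[8] C. S. Herz. Fourier transforms related to convex sets. *Ann. of Math.* 75 (1962), 81–92.

[9] E. Hlawka. Über Integrale auf konvexen Körpern I. *Monatsh. Math.* 54 (1950), 1–36.

[10] N. Linial, M. Luby, M. Saks and D. Zuckerman. Efficient construction of a small hitting set for combinatorial rectangles in high dimension. *Combinatorica* 17 (1997), 215–234.

[11] J. Matoušek. Tight upper bounds for the discrepancy of half-spaces. *Discrete Comput. Geom.* 13 (1995), 593–601.

[12] J. Matoušek. On discrepancy bounds via dual shatter function. *Mathematika* 44 (1997), 42–49.

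[13] J. Matoušek. *Geometric Discrepancy.* Springer, 1999.

[14] J. Matoušek, E. Welzl and L. Wernisch. Discrepancy and approximations for bounded VC-dimension. *Combinatorica* 13 (1993), 455–466.

[15] H. L. Montgomery. *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis.* American Mathematical Society, 1994.

[16] W. M. Schmidt. Irregularities of distribution IV. *Invent. Math.* 7 (1969), 55–82.

[17] W. M. Schmidt. Irregularities of distribution IX. *Acta Arith.* 27 (1975), 385–396.

[18] K. Soundararajan. Omega results for the divisor and circle problems. *Int. Math. Res. Not.* (2003), no. 36, 1987–1998.
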